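\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[$C^2$ boundary points of Teichm\"uller spaces]{On $C^2$ boundary points of bounded realizations of Teichm\"uller spaces and Lagrangian families along Levi leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded domain biholomorphic to a Teichm\"uller space of dimension at least $2$ has no boundary point near which its boundary is a $C^2$ hypersurface. No assumption is made on convexity or on the Levi form. To treat points where the Levi form degenerates, we replace the boundary by data attached to one Levi leaf, namely a symplectic space with a holomorphic family of Lagrangian subspaces. We show that these data exist for $C^2$ boundaries of uniformly squeezing domains. They determine a model domain with Heisenberg symmetry, which embeds into a limit of the Teichm\"uller space. A classification of such embeddings forces the boundary to be Levi-flat, and we exclude the Levi-flat case by showing that a fixed closed curve would have to be pinched along a set of positive measure.
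\end{abstract}

\maketitle\tableofcontents

\section{Introduction}

A \emph{bounded realization} of the Teichm\"uller space $T(S)$ of a surface $S$ of genus $g$ with $k$ punctures is a bounded domain $\Omega\subset\C^n$, $n=3g-3+k$, biholomorphic to $T(S)$. The Bers embeddings are the best known examples. Biholomorphisms need not extend to closures, so properties of a Bers boundary do not pass directly to other realizations.

We call $p\in\partial\Omega$ a \emph{$C^2$ point} if $\Omega\cap U=\{\rho>0\}$ for a neighborhood $U$ of $p$ and a function $\rho\in C^2(U)$ with $d\rho\neq0$. The \emph{Levi form} is then
\[
\mathcal L(Y):=-\sum\rho_{i\bar k}Y_i\overline{Y_k},\qquad Y\in\ker\partial\rho .
\]
It is positive semidefinite when $\Omega$ is pseudoconvex, as Teichm\"uller spaces are. Every $C^2$ point is a limit of $C^2$ points near which $\mathcal L$ has constant rank. We denote this rank by $m$ and set $r:=n-1-m$. Thus $r=0$ is the strongly pseudoconvex case and $m=0$ is the Levi-flat case.

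For $n=1$ the disc is a realization, and the question of how regular $\partial\Omega$ can be for $n\geq2$ has a long history. For closed surfaces, Yau observed that the whole boundary cannot be $C^2$ (see \cite[Theorem 1.2]{GS}), and Markovic proved that $\Omega$ cannot be convex \cite{Mar}. More generally, a bounded pseudoconvex domain with a quotient of finite K\"ahler--Einstein volume is a ball if its boundary is $C^2$, by Zimmer \cite{Zim}, and a product of balls if its boundary is piecewise $C^2$, by Pu and Wang \cite{PW}. These theorems constrain the entire boundary.

The local problem, where only one boundary point is constrained, was taken up by Gupta and Seshadri \cite{GS}. They conjectured that no boundary point is locally convex, and for closed surfaces they excluded strictly convex and strictly convexifiable points, which covers the case $r=0$. Liu and Wang excluded points of log-type convexity \cite{LW}. The most general local result known to us is due to Liu, Pu and Wang \cite{LPW}, who exclude locally convex points admitting a local peak function, and all locally convex points when $n=2$. They single out convex boundary patches filled by analytic discs as the remaining difficulty \cite[Problem 1.1]{LPW}. As far as we know, even a real-analytic Levi-degenerate patch had not been excluded in general.

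In the present paper we solve the local problem for $C^2$ points: \emph{if $n\geq2$, then no bounded realization of $T(S)$ has a $C^2$ point} (Theorem \ref{main}). There are two obstacles when $r>0$. The usual localization by peak functions is unavailable, and we do not know that any orbit of the mapping class group approaches the patch, so a whole collar of the patch might lie over the thin part of moduli space.

Our starting point is an idea of Sykes and Zelenko \cite{SZ}. They replace a real-analytic $2$-nondegenerate CR structure by the space of its Levi leaves, a contact manifold in which every leaf determines families of Lagrangian subspaces of the contact plane, and they build model structures from such data and a Heisenberg algebra. We carry this out along a single leaf, for a boundary that is only $C^2$ and need not be $2$-nondegenerate.

In Section \ref{leaves} we show that $C^2$ boundaries of uniformly squeezing domains contain enough Levi leaves. In Section \ref{model} we construct the Lagrangian family of a leaf and prove that it determines the scaling limit of the domain along that leaf (Proposition \ref{normal}). The limit is a Siegel domain of the third kind in the sense of Piatetski-Shapiro \cite{PS}, related to the models of \cite{GKS}. Scaling itself goes back to Pinchuk and Frankel \cite{Pin,Fra}.

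Section \ref{limits} collects the facts on Teichm\"uller spaces that we need, including a rigidity lemma that adapts an argument of Imayoshi and Shiga \cite{IS} (see also \cite{McM}). In Section \ref{charts} we embed the model into limits of $T(S)$ and classify these embeddings (Proposition \ref{classification}). The Heisenberg symmetry supplies the holomorphic families of discs to which the rigidity lemma applies, and the outcome is that $m=0$. Section \ref{proof} treats the Levi-flat case.

\section{Levi leaves in $C^2$ boundaries}\label{leaves}

Let $\B(R)\subset\C^n$ be the ball of radius $R$ about $0$, and let $\HH:=\{\re w>0\}$. The letters $c$ and $C$ denote positive constants. In this section and the next, $\Omega\subset\C^n$ is a bounded domain that is complete for the Kobayashi distance, hence pseudoconvex, and \emph{uniformly squeezing}. The latter means that for some $R$ and every $x\in\Omega$ there is a biholomorphism
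\[
\Theta_x:\Omega_x\to\Omega,\qquad \Theta_x(0)=x,\qquad \B(1)\subset\Omega_x\subset\B(R).
\]
Bounded realizations of Teichm\"uller spaces have both properties \cite{Roy,Yeu}. Let $\kappa$ be the Bergman kernel of $\Omega$ on the diagonal. Comparing $\Omega_x$ with the two balls and using the transformation rule gives
\begin{equation}\label{bergman}
\det\big((\log\kappa)_{i\bar k}\big)\geq c\kappa,\qquad \kappa(\Theta_x(y))\,|\det d\Theta_x(y)|^2\geq c\quad\forall\,y\in\B(1).
\end{equation}

Fix a $C^2$ point near which $\mathcal L$ has constant rank $m$. Choose affine coordinates $x=(w,z,\zeta)\in\C\times\C^m\times\C^r$ centered there such that
\[
\rho=\re w-f(\im w,z,\zeta),\qquad df(0)=0,
\]
and such that $\ker\mathcal L$ at $0$ is the $\zeta$-space. The derivatives of $\rho$ do not depend on $\re w$, so $\mathcal L$ is semidefinite of rank $m$ at every point of a small neighborhood $U$. We use the continuous frame consisting of $N:=\rho_w^{-1}\partial_w$, the fields $Z_i:=\partial_{z_i}-\rho_{z_i}N$, and fields $X_1,\dots,X_r$ spanning $\ker\mathcal L$ with $d\zeta_i(X_k)=\delta_{ik}$. Accordingly we write $Y=aN+Y_Z+Y_X$, where $a=\partial\rho(Y)$ and $Y_X$ has coefficients $d\zeta(Y)$.

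\begin{definition}
A \emph{Levi leaf} over a ball $B\subset\C^r$ is a holomorphic map $\lambda:B\to\partial\Omega\cap U$ with $\zeta\circ\lambda=\mathrm{id}$, or the image of such a map.
\end{definition}

Differentiating $\rho\circ\lambda=0$ shows that the tangent vectors of a leaf are null for $\mathcal L$, so they lie in $\ker \mathcal L$. Hence the $\bar\zeta$-derivatives of $\partial\rho\circ\lambda$ are multiples of $\partial\rho\circ\lambda$. In any holomorphic coordinates with $\rho_w\neq0$, this means that
\begin{equation}\label{ratio}
\rho_z/\rho_w\ \text{ is holomorphic along every Levi leaf.}
\end{equation}

For $C^3$ boundaries, leaves exist by the Frobenius theorem. In our setting $\ker\mathcal L$ is only continuous, and we obtain leaves from a volume estimate. Its proof is the maximum principle argument of the Ahlfors--Yau Schwarz lemma.

\begin{lemma}\label{volume}
Near $0$ we have $\kappa\leq C\rho^{-(m+2)}$.
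\end{lemma}

\begin{proof}
Let $b:=\epsilon^2-|x|^2$ with $\epsilon$ small. For small $\eta>0$ consider
\[
u:=-(m+2)\log(\rho-\eta)-2n\log b\quad\text{on }\{\rho>\eta,\ b>0\}\Subset\Omega .
\]
The function $\log\kappa-u$ has an interior maximum, where $0<i\partial\bar\partial\log\kappa\leq i\partial\bar\partial u$. In our frame, the diagonal entries of $i\partial\bar\partial u$ are at most $Cb^{-2}(\rho-\eta)^{-2}$ for $N$, at most $Cb^{-2}(\rho-\eta)^{-1}$ for $Z_i$, and at most $Cb^{-2}$ for $X_i$. By \eqref{bergman} and Hadamard's inequality, $\kappa\leq Ce^u$ at the maximum, and hence everywhere. The constant does not depend on $\eta$, so we may let $\eta\to0$.
\end{proof}

\begin{proposition}\label{existence}
Let $r>0$. There exist $\delta_0>0$ and a function $\epsilon(\delta)>0$ with the following property. For every $q\in\partial\Omega$ near $0$ there is a holomorphic map $\psi:\B(\delta_0)\to\partial\Omega\cap U$ with $\psi(0)=q$ such that, for every $\delta\leq\delta_0$, the set $\psi(\B(\delta))$ contains a Levi leaf over a ball of radius $\epsilon(\delta)$.
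\end{proposition}

\begin{proof}
As in the work of Diederich and Forn{\ae}ss \cite{DF}, put $u:=-\log\rho+A|x|^2$. We have $-\sum\rho_{i\bar k}Y_i\overline{Y_k}\geq c|Y_Z|^2-C|a||Y|$. So, for $A$ large and then $U$ small,
\begin{equation}\label{hessian}
\sum u_{i\bar k}Y_i\overline{Y_k}\geq\frac{|a|^2}{2\rho^2}+c\frac{|Y_Z|^2}{\rho}+|Y|^2\geq\frac14|\partial u(Y)|^2 .
\end{equation}
Since $\Omega$ is bounded, Cauchy's estimates give $\delta_0\leq\frac12$ such that $\Theta_x(\B(\delta_0))$ lies in a fixed compact subset of $U$ for all $x\in\Omega$ near $0$. The function $h:=u\circ\Theta_x$ satisfies $|\nabla h|^2\leq4\Delta h$. For a cutoff function $\varphi$, integration by parts and the Cauchy--Schwarz inequality then give $\int\varphi^2\Delta h\leq16\int|\nabla\varphi|^2$. Hence some $y\in\B(\delta/2)$ satisfies $\Delta h(y)\leq C\delta^{-2}$.

By \eqref{hessian}, the $N$-component of $d\Theta_x(y)$ is at most $C\rho/\delta$ and its $Z$-components are at most $C\rho^{1/2}/\delta$, where $\rho$ is evaluated at $\Theta_x(y)$. Therefore
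\[
|\det d\Theta_x(y)|\leq C\delta^{-(m+1)}\rho^{1+m/2}\,\big|\Lambda^rd(\zeta\circ\Theta_x)(y)\big|.
\]
By \eqref{bergman} and Lemma \ref{volume}, the left side is at least $c\rho^{1+m/2}$. Thus
\begin{equation}\label{rank}
\big|\Lambda^rd(\zeta\circ\Theta_x)(y)\big|\geq c\,\delta^{m+1}.
\end{equation}

Let $\psi$ be a limit of maps $\Theta_x$ as $x\to q$. It takes values in $\partial\Omega$ because $\Omega$ is complete, and it satisfies \eqref{rank} at some point $y$ with $|y|\leq\delta/2$. The derivatives of $\psi$ are bounded independently of $q$. The inverse function theorem, applied to $\zeta\circ\psi$ on a suitable coordinate $r$-plane through $y$, gives the required leaf.
\end{proof}

\section{The Lagrangian family of a leaf and its model domain}\label{model}

Let $B\subset\C^r$ be a ball about $0$, which is a point if $r=0$. Let $\sigma$ be a holomorphic map from $B$ to the symmetric $m\times m$ matrices with $\sigma(0)=0$ and $\|\sigma\|\leq\frac12$. Write $v\cdot v':=\sum v_iv_i'$, and set $\ell_v(\zeta):=v+\sigma(\zeta)\bar v$ for $v\in\C^m$. The formula
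\begin{equation}\label{Q}
Q_\zeta\big(\ell_v(\zeta)\big):=\re\big(\bar v\cdot\ell_v(\zeta)\big)
\end{equation}
defines real quadratic forms on $\C^m$ with $Q_\zeta(z)\geq\frac29|z|^2$.

\begin{definition}
The \emph{model} of $\sigma$ is $M:=\{(w,z,\zeta)\in\C\times\C^m\times B\mid\re w>Q_\zeta(z)\}$, with base point $o:=(1,0,0)$.
\end{definition}

Each fiber $M_\zeta$ of $M\to B$ is biholomorphic to the ball of $\C^{m+1}$, as one sees by absorbing the pluriharmonic part of $Q_\zeta$ into $w$. The model has the automorphisms
\[
\tau_{v,s}(w,z,\zeta):=(w+2\bar v\cdot z+\bar v\cdot\ell_v+is,\ z+\ell_v,\ \zeta),\qquad d_t(w,z,\zeta):=(t^2w,tz,\zeta),
\]
where $v\in\C^m$, $s\in\R$ and $t>0$. They generate a group $\mathbf S$, the Heisenberg group extended by dilations, which is transitive on each fiber. The map
\[
\chi:\HH\times\C^m\times B\to M,\qquad\chi(w,v,\zeta):=\tau_{v,0}(w,0,\zeta),
\]
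is a real-analytic diffeomorphism that is holomorphic in $(w,\zeta)$. We call the complex submanifolds $\chi(w,v,B)$ the \emph{sections} of $M$. The group $\mathbf S$ permutes them.

\begin{lemma}\label{fatou}
If $f$ is bounded and holomorphic on $M$, then for almost every $(v,s)$ the functions $f\circ\tau_{v,s}\circ d_t$ converge locally uniformly, as $t\to0$, to a function of $\zeta$ alone.
\end{lemma}

\begin{proof}
For $x\in M_\zeta$, the curve $\tau_{v,s}(d_tx)$ stays at bounded distance from a geodesic ray of the ball $M_\zeta$ ending at $\tau_{v,s}(0,0,\zeta)$. Bounded holomorphic functions on the ball have admissible limits almost everywhere \cite{Kor}. Apply this to a countable dense set of $\zeta$ and use Montel's theorem.
\end{proof}

Let $\mathcal C:=\{(w,z)\mid\re w+\frac12|w|\geq\frac18|z|^2\}$. On $\mathcal C$ the function $\sqrt{w+1}$ has positive real part and $|z|^2\leq12|w|$. So a sequence of holomorphic maps from a connected manifold to $\mathcal C$ is locally bounded as soon as it is bounded along one convergent sequence of points.

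\begin{definition}
Let $\lambda$ be a Levi leaf over $B$ and let $U$ be a neighborhood of it with $\zeta(U)=B$. A \emph{scaling sequence} for $M$ consists of injective holomorphic maps $G_j:\Omega\cap U\to\mathcal C\times B$ preserving $\zeta$ such that
\begin{enumerate}
\item every compact subset of $M$ lies in the image of $G_j$ for large $j$;
\item every compact subset of $(\C^{1+m}\times B)\setminus\overline M$ misses this image for large $j$;
\item $G_j^{-1}\to\lambda\circ\zeta$ locally uniformly on $M$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{normal}
After a translation of $\zeta$, some Levi leaf admits a scaling sequence for the model of some $\sigma$.
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates along a leaf.} Take a leaf near $0$ from Proposition \ref{existence}, or a boundary point if $r=0$. We change $w$ and $z$ holomorphically, always keeping $\zeta$ up to translation, and we shrink $B$ and $U$ when needed. First make the leaf equal to $\{w=z=0\}$. By \eqref{ratio}, adding to $w$ a function linear in $z$ makes $\rho_z=0$ on the leaf. Then, uniformly in $\zeta$,
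\[
\rho=\re(a(\zeta)w)-q_\zeta(z)+o(|w|+|z|^2),
\]
where $a\neq0$ and $q_\zeta$ is a real quadratic form with positive definite Hermitian part.

We claim that $\vartheta:=\arg a$ is pluriharmonic. On the pseudoconvex set $\Omega\cap U\cap\{z=0\}$, minus the logarithm of the boundary distance along the $w$-lines is plurisubharmonic. Rescaling $w$, we find that $-\log\re(e^{i\vartheta(\zeta)}w)$ is plurisubharmonic where it is defined. On a small disc in a complex line in $B$, choose a holomorphic function $y$ with $\re y=-\vartheta$ on the boundary circle, and substitute $w=e^{iy}$. Then $-\log\cos(\vartheta+\re y)$ is subharmonic and nonnegative, and it vanishes on the circle. So $\vartheta=-\re y$ on the disc, which proves the claim.

Multiplying $w$ by a holomorphic function of $\zeta$, we may therefore assume $a>0$. With $Q_\zeta:=q_\zeta/a(\zeta)$, Taylor's formula gives
\begin{equation}\label{taylor}
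\rho/a=\re w-Q_\zeta(z)+o(|w|+|z|^2),\qquad \rho_z/\rho_w=-2\,\partial_zQ_\zeta(z)+O(|w|)+o(|z|).
\end{equation}
Linear changes of $z$ and the addition to $w$ of holomorphic quadratic forms in $z$, both depending holomorphically on $\zeta$, preserve the shape of \eqref{taylor}. Using them we arrange $Q_0(z)=|z|^2$. After shrinking, $Q_\zeta(z)\geq\frac29|z|^2$ and $\overline\Omega\cap U\subset\mathcal C\times B$.

\emph{Step 2: infinitesimal deformations of the leaf.} For a ball $B'\subset B$, let $V(B')$ be the real vector space of holomorphic maps $\ell:B'\to\C^m$ for which $P_\ell(\zeta):=\partial_zQ_\zeta(\ell(\zeta))$ is holomorphic. The function $Q_\zeta(\ell)=\re(P_\ell\cdot\ell)$ is pluriharmonic and nonnegative, so $\ell$ vanishes identically if it vanishes at one point. Thus $\dim V(B')\leq2m$. Choose $B'$ for which this dimension is largest. We claim that it equals $2m$, which is clear if $r=0$.

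Suppose not. Let $\zeta_0$ be the center of $B'$ and choose $z_0$ that is not the value at $\zeta_0$ of an element of $V(B')$. The point $x_0:=(Q_{\zeta_0}(z_0),z_0,\zeta_0)$ has a compact neighborhood $K$ over $B'$ such that, for all $(w,z,\zeta)\in K$, the vector $z$ is not the value at $\zeta$ of an element of $V(B')$. Choose $q_t\in\partial\Omega$ with $d_t^{-1}q_t\to x_0$ as $t\to0$, and let $\psi_t$ be the corresponding maps of Proposition \ref{existence}.

On a ball independent of $t$, the maps $d_t^{-1}\circ\psi_t$ take values in $\mathcal C\times B$, so they are equicontinuous. Hence they send a fixed ball $\B(\delta)$ into $K$ for all small $t$. We obtain Levi leaves over balls of radius $\epsilon(\delta)$ whose images under $d_t^{-1}$ lie in $K$. Along a subsequence, these images converge over a fixed ball $B''\subset B'$ to a holomorphic graph $(w(\zeta),\ell(\zeta),\zeta)$ in $K$. By \eqref{ratio} and \eqref{taylor}, the holomorphic functions $t^{-1}\rho_z/\rho_w$ along the leaves converge to $-2P_\ell$. So $\ell\in V(B'')$, and $\ell$ is not the restriction of an element of $V(B')$. This contradicts maximality.

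\emph{Step 3: normal form.} Replace $B$ by $B'$, move its center to $0$, and normalize $Q_0(z)=|z|^2$ again. Index the elements of $V:=V(B)$ as $\ell_v$ with $v=\ell_v(0)$, and write $P_v:=P_{\ell_v}$. The expression $\re(P_v\cdot\ell_{v'})$ is the polarization of $Q_\zeta$, so it is symmetric. Hence the holomorphic function $P_v\cdot\ell_{v'}-P_{v'}\cdot\ell_v$ is purely imaginary and therefore constant:
\begin{equation}\label{symplectic}
P_v\cdot\ell_{v'}-P_{v'}\cdot\ell_v=\bar v\cdot v'-\bar v'\cdot v .
\end{equation}
A linear change of $z$ makes the complex linear part of $v\mapsto\ell_v(\zeta)$ the identity, so that $\ell_v=v+\sigma(\zeta)\bar v$ with $\sigma$ holomorphic and $\sigma(0)=0$. Write $P_v=A_1(\zeta)\bar v+A_2(\zeta)v$. The part of \eqref{symplectic} that is complex bilinear in $(v,v')$ shows that $A_2$ is symmetric. Replacing $w$ by $w-z\cdot A_2z$ then makes $A_2=0$. The remaining parts of \eqref{symplectic} give $A_1=\mathrm{Id}$ and $\sigma^T=\sigma$. Thus $Q_\zeta$ is given by \eqref{Q}. After a last shrinking of $B$ and $U$, formula \eqref{taylor} shows that $G_j:=d_{t_j}^{-1}$ is a scaling sequence for any $t_j\to0$.
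\end{proof}

\begin{remark}
Formula \eqref{symplectic} makes $V$ a symplectic space, and the kernels of the evaluation maps $V\otimes\C\to\C^m$ at the points $\zeta\in B$ form a holomorphic family of Lagrangian subspaces, encoded by $\sigma$. For a real-analytic $2$-nondegenerate boundary, $V\otimes\C$ is a contact plane of the Levi leaf space and this is one of the two conjugate families of \cite{SZ}.
\end{remark}

\section{Pointed limits of Teichm\"uller spaces}\label{limits}

By theorems of Royden and Earle--Kra \cite{Roy,EK}, the Kobayashi metric of $T(S)$ is the Teichm\"uller metric, and the automorphism group of $T(S)$ is discrete if $\dim T(S)\geq2$. One-dimensional Teichm\"uller spaces are discs, so we count $\HH$ as a Teichm\"uller space.

A \emph{curve} will mean an isotopy class of essential nonperipheral simple closed curves, and $l_\alpha$ is the hyperbolic length of a curve $\alpha$. We recall three standard facts.
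\begin{enumerate}
\item[(T1)] The function $l_\alpha$ has no critical points, and $\log l_\alpha$ is Lipschitz for the Teichm\"uller distance, uniformly in $\alpha$.
\item[(T2)] The function $l_\alpha$ is the restriction to the diagonal of a holomorphic function with positive real part on $T(S)\times\overline{T(S)}$, namely the complex length in quasi-Fuchsian space.
\item[(T3)] In a Bers embedding, let $\varrho_\phi$ be the holonomy of the projective structure $\phi$. For nontrivial nonperipheral $\alpha\in\pi_1(S)$, the function $e_\alpha(\phi):=\operatorname{tr}^2\varrho_\phi(\alpha)-4$ is entire and has no zeros in $T(S)$. By Bers' inequality, $e_\alpha\to0$ whenever $l_\alpha\to0$ \cite{Ber}.
\end{enumerate}

\begin{lemma}\label{rigidity}
Let $T$ be a Teichm\"uller space in a Bers embedding and let $f:\HH\times B\to T$ be holomorphic. If $\lim_{t\to0}f(t+is,0)$ lies in $\partial T$ for all $s$ in a set of positive measure, then $f$ does not depend on $\zeta\in B$.
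\end{lemma}

\begin{proof}
The countably many bounded functions $e_\alpha\circ f(\cdot,0)$ have nonzero boundary values almost everywhere. So, for $s$ in a set of positive measure, the limit $\phi\in\partial T$ has no accidental parabolics. Its group is then totally degenerate, that is, its domain of discontinuity is just its invariant component \cite{Ber,Mas}.

Fix $\zeta$. The points $f(t+is,\zeta)$ and $f(t+is,0)$ stay at bounded distance, so their groups are conjugate by uniformly quasiconformal maps that are conformal on the invariant components. Hence the group of any limit point $\phi'$ of $f(t+is,\zeta)$ is conjugate to that of $\phi$ by a quasiconformal map that is conformal off the limit set. By Sullivan's theorem \cite{Sul} this map is M\"obius, so $\phi'=\phi$. The bounded function $f(\cdot,\zeta)-f(\cdot,0)$ thus has zero boundary values on a set of positive measure, and it vanishes.
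\end{proof}

\begin{definition}
Let $P$ and $P'$ be products of Teichm\"uller spaces, and let $x_j\in P$. We call $P'$ a \emph{pointed limit} of $(P,x_j)$ if there are injective holomorphic maps $\Theta_j$ from open sets exhausting $P'$ into $P$ with the following property. For every $R$ there is a compact set $K\subset P'$ such that $\Theta_j(K)$ contains the Kobayashi ball of radius $R$ about $x_j$ for large $j$.
\end{definition}

Holomorphic discs can be transported in both directions by $\Theta_j$ after an arbitrarily small shrinking. Hence the pullbacks of the Kobayashi metric of $P$ converge locally uniformly to that of $P'$, which is the maximum of the metrics of the factors.

\begin{lemma}\label{pointed}
Every sequence $x_j\in T(S)$ has a subsequence with a pointed limit
\[
P=\HH^p\times T(S\setminus\gamma),
\]
where $\gamma=\{\gamma_1,\dots,\gamma_p\}$ is a possibly empty set of disjoint curves and $T(S\setminus\gamma)$ is the product of the Teichm\"uller spaces of the complementary pieces. The points $\Theta_j^{-1}(x_j)$ converge to some $y\in P$. After changing the marking of each $x_j$, the following hold.
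\begin{enumerate}
\item We have $l_{\gamma_i}(x_j)\to0$ and $l_{\gamma_i}\circ\Theta_j/l_{\gamma_i}(x_j)\to1/\re u_i$, where $u_i$ is the coordinate of the $i$th factor $\HH$.
\item If $\alpha$ is a curve of a piece of $S\setminus\gamma$, then $l_\alpha\circ\Theta_j$ converges to the function $l_\alpha$ of the corresponding factor.
\item A sequence of curves $\alpha_j$ with $l_{\alpha_j}(x_j)$ bounded has a constant subsequence of one of these two kinds.
\end{enumerate}
The convergence in (1) and (2) is locally uniform with all derivatives.
\end{lemma}

In cases (1) and (2) we say that the curve \emph{belongs} to the corresponding factor.

\begin{proof}
We use the following description of degenerations \cite{HK}. Divide $T(S)$ by the group of Dehn twists about $\gamma$ and add the nodal surfaces on which some curves of $\gamma$ are pinched. The result is a complex manifold $\mathcal Q$, in which the loci where $\gamma_i$ is pinched are smooth divisors crossing normally along $\mathcal N:=T(S\setminus\gamma)$. By compactness of the Deligne--Mumford space, after passing to a subsequence and changing markings, the images of $x_j$ converge in $\mathcal Q$ to a point of $\mathcal N$ for some $\gamma$.

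The manifold $\mathcal N$ is Stein and contractible. It therefore has a Stein neighborhood \cite{Siu} with a holomorphic retraction $\nu$ onto $\mathcal N$ and defining functions $\mu_i$ of the divisors. So $(\mu,\nu)$ identifies a neighborhood of $\mathcal N$ with a neighborhood of $\{0\}\times\mathcal N$ in $\C^p\times\mathcal N$. The monodromy around $\mu_i=0$ is the twist about $\gamma_i$, so $\xi_i:=-\log\mu_i$ and $\nu$ are injective coordinates on the corresponding part of $T(S)$. Define $\Theta_j(u,\nu)$ by
\[
\xi_i=u_i\re\xi_i(x_j)+i\im\xi_i(x_j).
\]
Since $\re\xi_i(x_j)\to\infty$, the domains of these maps exhaust $P$.

By (T1), on the ball of radius $R+1$ about $x_j$ the lengths of the $\gamma_i$ tend uniformly to $0$, while the lengths of fixed curves filling the pieces stay bounded. So for large $j$ this ball lies in the coordinate neighborhood, over a fixed compact subset of $\mathcal N$, and $\re\xi_i>0$ on it. The Schwarz lemma for $\xi_i$ on Teichm\"uller discs through $x_j$ shows that, on the ball of radius $R$, the coordinate $u_i$ stays in a fixed compact subset of $\HH$. Thus $P$ is a pointed limit.

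Item (1) follows from the asymptotics $l_{\gamma_i}\sim2\pi^2/\log(1/|\mu_i|)$ of \cite{Wol}. Item (2) is the continuity of lengths at nodal surfaces, and (3) follows from the collar lemma. By (T2), the normalized length functions extend to normal families of holomorphic functions, which gives the convergence of derivatives.
\end{proof}

Pointed limits of products are taken factor by factor. In a factor where the points converge we may take identity maps, and in a disc factor we may take automorphisms.

\section{Leaf charts and the main result}\label{charts}

\begin{definition}
Let $M$ be a model and $P$ a product of Teichm\"uller spaces. A \emph{leaf chart} is a holomorphic map $F:M\to P$ for which there is a bounded holomorphic map $\pi:P\to\C^r$ such that $\pi\circ F=\zeta$ and $F$ is a biholomorphism onto a connected component of $\pi^{-1}(B)$.
\end{definition}

In particular, $F(M_0)=F(M)\cap\pi^{-1}(0)$ is closed in $P$.

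\begin{lemma}\label{limitchart}
Let $G_j$ be either
\begin{enumerate}
\item[(a)] a scaling sequence of a bounded realization $P=\Omega$, or
\item[(b)] the sequence $g_j^{-1}\circ F^{-1}$, where $F:M\to P$ is a leaf chart and $g_j\in\mathbf S$.
\end{enumerate}
Let $(P',\Theta_j)$ be a pointed limit of $(P,G_j^{-1}(o))$. Then a subsequence of $\Theta_j^{-1}\circ G_j^{-1}$ converges to a leaf chart $F':M\to P'$.
\end{lemma}

\begin{proof}
Holomorphic maps do not increase Kobayashi distances, so a subsequence converges to a holomorphic map $F':M\to P'$. In case (a), put $\pi:=\zeta|_\Omega$. In both cases we may assume that $\pi\circ\Theta_j$ converges to a bounded map $\pi'$, and then $\pi'\circ F'=\zeta$.

In case (b), let $W$ be the component of $\pi'^{-1}(B)$ containing $F'(M)$. In case (a), we may assume that $\Theta_j$ converges to a map $\psi:P'\to\overline\Omega$. Then $\psi\circ F'=\lambda\circ\zeta$, and we let $W$ be the component of $\psi^{-1}(U)$ containing $F'(M)$.

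In both cases, $G_j\circ\Theta_j$ is defined for large $j$ on any given relatively compact connected open subset of $W$ containing $F'(o)$. It takes values in $\mathcal C\times B$ and equals $o$ at points converging to $F'(o)$. So a subsequence converges to a map $G:W\to\overline M$ with $G\circ F'=\mathrm{id}$ and $\zeta\circ G=\pi'$. By Hurwitz's theorem the Jacobian of $G$ has no zeros. Hence $G$ is open and takes values in $M$. The identity $F'\circ G=\mathrm{id}$ holds on the open set $F'(M)$, so it holds on $W$. Thus $F'$ is a biholomorphism onto $W$, which finishes case (b).

In case (a) we now have $\psi=\lambda\circ\pi'$ on $W$. If $x\in\overline W$ and $\pi'(x)\in B$, then $\psi(x)=\lambda(\pi'(x))\in U$, so $x\in W$. Therefore $W$ is a component of $\pi'^{-1}(B)$.
\end{proof}

\begin{proposition}\label{classification}
Let $F:M\to P$ be a leaf chart. Then $m=0$, so that $M=\HH\times B$. Moreover, exactly one component of $F$ is independent of $\zeta$. The corresponding factor of $P$ is one-dimensional, and this component maps $\HH$ biholomorphically onto it.
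\end{proposition}

\begin{proof}
Realize each factor $P_i$ of $P$ by a Bers embedding, and let $F_i$ be the corresponding component of $F$. Call $P_i$ \emph{active} if $F_i$ is constant on every section of $M$. Write $P=P_A\times P_I$ and $F=(F_A,F_I)$, where $P_A$ is the product of the active factors. Since $F_A$ is a submersion and the sections have dimension $r$,
\begin{equation}\label{dimA}
\dim P_A\leq m+1.
\end{equation}

By Lemma \ref{fatou}, for almost every $(v,s)$ each $F_i\circ\tau_{v,s}\circ d_t$ converges to a map $\phi^i_{v,s}(\zeta)$. Suppose that $\phi^i_{v,s}(0)\in\partial P_i$ on a set of positive measure. We have $\tau_{v,s}(d_to)=\chi(t^2+is,v,0)$. By Fubini's theorem and Lemma \ref{rigidity}, the map $F_i(\chi(w,v,\zeta))$ is independent of $\zeta$ for all $v$ in a set of positive measure. It is real-analytic in $v$, so the same holds for every $v$, and $P_i$ is active. (If $m=0$ there is only one $v$.)

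We can therefore fix $(v,s)$ such that $F_I\circ\tau_{v,s}\circ d_t$ converges to a map $\phi(\zeta)$ with $\phi(0)\in P_I$. Apply Lemma \ref{limitchart}(b) with $g_j=\tau_{v,s}\circ d_{t_j}$ and $t_j\to0$, taking identity maps on $P_I$. This gives a leaf chart
\[
F'=(F_A',\phi\circ\zeta):M\to P_A'\times P_I,\qquad\dim P_A'=\dim P_A .
\]
Since $F'$ is open, $\dim P_I\leq r$. Together with \eqref{dimA} this yields $\dim P_A'=m+1$. Thus $F'(M_0)$ is both open and closed in $P_A'\times\{\phi(0)\}$, so the product of Teichm\"uller spaces $P_A'$ is biholomorphic to the ball $M_0$.

By H.~Cartan's theorem, the identity component of the automorphism group of a product of bounded domains is the product of the identity components. The ball is homogeneous, so no factor of $P_A'$ has a discrete automorphism group. Hence $P_A'$ is a polydisc, and a polydisc is biholomorphic to a ball only in dimension one. So $m=0$ and $P_A$ is a single disc.

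Now $F_A$ is a locally injective function of $w\in\HH$. Its derivative, measured in the hyperbolic metrics, is bounded away from zero. Indeed, suppose it tends to zero along points $w_j$. Apply Lemma \ref{limitchart}(b) with $g_jo=(w_j,0)$, taking automorphisms on $P_A$. The resulting leaf chart has a component with zero differential at $o$, which is impossible. Since $\HH$ is complete, $F_A$ is a covering of the disc $P_A$, and so it is a biholomorphism.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $S$ be a surface of finite type with $n=\dim T(S)\geq2$, and let $\Omega\subset\C^n$ be a bounded domain biholomorphic to $T(S)$. Then no point of $\partial\Omega$ is a $C^2$ point.
\end{theorem}

The proof is completed in Section \ref{proof}.

\begin{remark}
Theorem \ref{main} confirms \cite[Conjecture 2]{GS} at $C^2$ points and answers \cite[Problem 1.1]{LPW} negatively for $C^2$ patches. It says nothing about convex patches that are nowhere $C^2$. Note also that the bidisc has Levi-flat $C^2$ points and admits leaf charts. So the Levi-flat case cannot be excluded by examining one limit at a time, and the next section compares the limits at different boundary points.
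\end{remark}

\section{Proof of Theorem \ref{main}}\label{proof}

Suppose that $\Omega$ has a $C^2$ point, and pass to a nearby point around which the Levi form has constant rank $m$. Proposition \ref{normal} and Lemmas \ref{pointed} and \ref{limitchart} produce a leaf chart. By Proposition \ref{classification}, $m=0$. We identify $\Omega$ with $T(S)$ and return to the affine coordinates $(w,\zeta)$ of Section \ref{leaves}.

\subsection{Scaling along a slice}
Since $m=0$, the distribution $\ker\partial\rho$ on the boundary is $C^1$ and involutive. Take $U=\{|w|<\epsilon_0\}\times B$ with $\epsilon_0$ small and $B$ much smaller. The slice $D:=\Omega\cap U\cap\{\zeta=0\}$ is a Jordan domain. Let $h$ be its hyperbolic metric of curvature $-1$. Let $I\subset\partial D$ be a short closed arc about $0$, parametrized by arc length in the direction of increasing $\im w$.

By the Frobenius theorem, each $q\in I$ lies on a Levi leaf $w=\varphi_q(\zeta)$ over $B$, and $\varphi_q(\zeta)$ is $C^1$ in $(q,\zeta)$. The function $E_q:=-i\,\partial_q\varphi_q$ is holomorphic in $\zeta$ and close to $1$. Put
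\[
w_q:=\frac{w-\varphi_q(\zeta)}{E_q(\zeta)} .
\]
In each $w$-line, $\partial\Omega$ is a graph of small slope, tangent at $\varphi_q(\zeta)$ to the line $\re w_q=0$. Hence, if $q_j\to q$ and $t_j\to0$, the maps $G_j:=(w_{q_j}/t_j,\zeta)$ form a scaling sequence for $\HH\times B$.

The points $x=q+tE_q(0)$ with $q\in I$ and $0<t<t_0$ form a collar in $D$, on which $(q,t)$ are continuous coordinates. At such a point we define the hyperplane $\mathcal H(x):=\ker dw_q\subset T_x\Omega$. We write $x\to I$ for $t\to0$.

Let $x_j\to I$ be any sequence, with coordinates $(q_j,t_j)$, so that $G_j(x_j)=o$. After passing to a subsequence, we obtain a pointed limit $P$ as in Lemma \ref{pointed} and a leaf chart $F=\lim\Theta_j^{-1}\circ G_j^{-1}$. By Proposition \ref{classification}, $P=P_A\times P_I$ with a single active factor $P_A$. This factor is either the half-plane of some $\gamma_i$ or the space $T(Y)$ of a piece $Y$ with $\dim T(Y)=1$. Moreover:
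\begin{enumerate}
\item[(L1)] The pullbacks of $\mathcal H(x_j)$ under $\Theta_j$ converge to $dF(\ker dw)$, which is the tangent space of $P_I$.
\item[(L2)] The simply connected domains $G_j(D)$ converge to $\HH$ in the sense of Carath\'eodory. So their hyperbolic metrics converge smoothly to that of $\HH$, for which $F_A$ is an isometry.
\end{enumerate}

\subsection{Active curves}
For a curve $\alpha$ define the continuous function
\[
a_\alpha(x):=\frac{\|\partial l_\alpha|_{\mathcal H(x)}\|}{\|\partial l_\alpha\|}\in[0,1]
\]
on the collar, with norms dual to the Teichm\"uller metric. Call $\alpha$ \emph{active at $x$} if $a_\alpha(x)<\frac12$.

Consider a limit as above and a curve $\alpha$ belonging to a factor of $P$. By Lemma \ref{pointed} and (T1), the normalized lengths of $\alpha$ converge smoothly to a function of that factor alone, without critical points. The metric of $P$ is the maximum of the metrics of its factors, so (L1) gives
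\begin{equation}\label{dichotomy}
a_\alpha(x_j)\to0\ \text{ if $\alpha$ belongs to $P_A$},\qquad a_\alpha(x_j)\to1\ \text{ otherwise}.
\end{equation}

\begin{lemma}\label{collar}
There are constants $0<2\varepsilon<L$ such that the following hold on the collar when $t_0$ is small enough.
\begin{enumerate}
\item If $l_\alpha(x)\leq L$, then $a_\alpha(x)\notin[\frac14,\frac34]$.
\item At most one curve $\alpha$ with $l_\alpha(x)\leq2\varepsilon$ is active at $x$, and for such a curve $\operatorname{Hess}_h(l_\alpha|_D)\geq\frac12l_\alpha h$ at $x$.
\item Let $\mathcal G$ be the set of points of the collar at which no active curve is shorter than $\varepsilon$. There is a locally constant assignment $x\mapsto Y(x)$ on $\mathcal G$ of isotopy classes of subsurfaces with $\dim T(Y(x))=1$, such that the lengths at $x$ of the boundary curves of $Y(x)$ tend to $0$ as $x\to I$ in $\mathcal G$.
\end{enumerate}
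\end{lemma}

\begin{proof}
We begin with (2). If it failed for every $\varepsilon$ and $t_0$, it would fail along a sequence $x_j\to I$ with active curves whose lengths tend to $0$. In a limit, such a curve is one of the $\gamma_i$, and by \eqref{dichotomy} its half-plane is $P_A$. So there is only one such curve. Its normalized length on the rescaled slice converges smoothly to $1/\re F_A(w)$. The function $1/\re u$ on $\HH$ has Hessian equal to itself times the hyperbolic metric. By (L2), the inequality in (2) holds for large $j$, which is a contradiction.

Fix such an $\varepsilon$. By Mumford's compactness theorem there is $L>2\varepsilon$ such that every once-punctured torus or four-punctured sphere with systole at least $\varepsilon$ has two distinct curves shorter than $L$. Item (1) follows from Lemma \ref{pointed}(3) and \eqref{dichotomy}.

For (3), consider a limit along a sequence $x_j\to I$ in $\mathcal G$. The active factor is not the half-plane of a curve $\gamma_i$, since that curve would be active and arbitrarily short. So it is $T(Y)$ for a piece $Y$, and by \eqref{dichotomy} the limit point in $T(Y)$ has systole at least $\varepsilon$. Hence, for large $j$, at least two curves shorter than $L$ are active at $x_j$, and all active curves of length at most $L$ are curves of $Y$. Any two distinct curves of $Y$ fill $Y$, and the boundary curves of $Y$ are among the $\gamma_i$.

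This applies to a subsequence of every sequence $x_j\to I$ in $\mathcal G$. So, for small $t_0$, we may define $Y(x)$ as the subsurface filled by any two distinct active curves shorter than $L$, and its boundary lengths tend to $0$. Being active and shorter than $L$ is an open condition, so $Y(x)$ is locally constant.
\end{proof}

\subsection{A curve that stays short}
The set $\mathcal G$ need not be connected a priori, so we study its complement. All geometric terms in this subsection refer to $(D,h)$. Choose an open half-plane $D_0$ whose closure in $D$ lies in the collar and whose ideal boundary lies in the interior of $I$.

By Lemma \ref{collar}(1), on each component of $\{l_\alpha<\varepsilon\}\cap D_0$ the curve $\alpha$ is either everywhere active or nowhere active. Call the components of the first kind \emph{pockets}. Their union is $D_0\setminus\mathcal G$.

Let $O$ be a pocket of $\alpha$. By Lemma \ref{collar}(1) and (2), near any point of $\overline O$ the curve $\alpha$ is the only active curve of length at most $2\varepsilon$, and $l_\alpha$ is convex. So a small disc about this point meets $O$ in a convex set and meets no other pocket. Only finitely many curves become shorter than $\varepsilon$ on a compact set. Hence the pockets form a locally finite family with disjoint closures. Each pocket is connected and locally convex, so it is convex by Tietze's theorem.

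The closure $\overline O$ contains no complete geodesic, because along such a geodesic $l_\alpha$ would be a bounded positive function with $l_\alpha''\geq\frac12l_\alpha$. By convexity, $O$ has at most one ideal point. Radial projection from an interior point then shows that $\partial O$ is the continuous image of a circle with at most one point removed. So $\partial O$ is connected.

If $\overline O$ does not meet the geodesic $\partial D_0$, then $\partial O\subset\mathcal G$, and $Y(x)$ is constant on $\partial O$. In this case we extend $Y(x)$ to $O$ by that constant.

The remaining pockets can be avoided. Choose a half-plane $D_1\subset D_0$ whose closure, including ideal points, is disjoint from that of $\partial D_0$. All geodesic segments from $\partial D_0$ to $D_1$ meet a fixed compact set. So only finitely many pockets meet $D_1$ and have closure meeting $\partial D_0$. Each has at most one ideal point, so some half-plane $D_2\subset D_1$ is disjoint from all of them. The extended assignment $Y(x)$ is defined and locally constant on $D_2$. It is therefore equal to a fixed subsurface $Y$.

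Since $\dim T(Y)=1<n$, the subsurface $Y$ has a boundary curve $\alpha_0$ that is essential and nonperipheral in $S$. Consider a geodesic ray from a fixed point of $D$ to an interior point of the ideal boundary of $D_2$. Unless its endpoint is one of the countably many ideal points of pockets, no tail of the ray lies in a pocket. The ray then contains a sequence of points of $\mathcal G\cap D_2$ tending to $I$. Along this sequence $l_{\alpha_0}\to0$ by Lemma \ref{collar}(3), and so $e_{\alpha_0}\to0$ by (T3).

Identify $D$ with the unit disc by a Riemann map. The function $e_{\alpha_0}|_D$ is bounded and holomorphic, so it has radial limits almost everywhere, and we have shown that they vanish almost everywhere on an arc. Hence $e_{\alpha_0}$ vanishes identically on $D$. This contradicts (T3) and proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{Ber} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups. I}, Ann. of Math. 91 (1970), 570--600.
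\bibitem{DF} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. 39 (1977), 129--141.
\bibitem{EK} C. Earle and I. Kra, \emph{On holomorphic mappings between Teichm\"uller spaces}, in: Contributions to Analysis, Academic Press, 1974, 107--124.
\bibitem{Fra} S. Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. 163 (1989), 109--149.
\bibitem{GKS} J. Gregorovi\v c, M. Kol\'a\v r and D. Sykes, \emph{Models of $2$-nondegenerate CR hypersurface in $\C^N$}, arXiv:2404.06525.
\bibitem{GS} S. Gupta and H. Seshadri, \emph{On domains biholomorphic to Teichm\"uller spaces}, arXiv:1701.06860.
\bibitem{HK} J. Hubbard and S. Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014), 261--313.
\bibitem{IS} Y. Imayoshi and H. Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in: Holomorphic Functions and Moduli II, Springer, 1988, 207--219.
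\bibitem{Kor} A. Kor\'anyi, \emph{Harmonic functions on Hermitian hyperbolic space}, Trans. Amer. Math. Soc. 135 (1969), 507--516.
\bibitem{LPW} J. Liu, X. Pu and L. Wang, \emph{Local convexity obstructions for bounded realizations of Teichm\"uller space}, arXiv:2611.04653.
\bibitem{LW} J. Liu and H. Wang, \emph{Localization of the Kobayashi metric and applications}, arXiv:2004.07421.
\bibitem{Mar} V. Markovic, \emph{Carath\'eodory's metrics on Teichm\"uller spaces and $L$-shaped pillowcases}, Duke Math. J. 167 (2018), 497--535.
\bibitem{Mas} B. Maskit, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups. II}, Ann. of Math. 91 (1970), 607--639.
\bibitem{McM} C. McMullen, \emph{From dynamics on surfaces to rational points on curves}, Bull. Amer. Math. Soc. 37 (2000), 119--140.
\bibitem{PS} I. Piatetski-Shapiro, \emph{Automorphic Functions and the Geometry of Classical Domains}, Gordon and Breach, 1969.
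\bibitem{Pin} S. Pinchuk, \emph{The scaling method and holomorphic mappings}, Proc. Sympos. Pure Math. 52, Part 1 (1991), 151--161.
\bibitem{PW} X. Pu and L. Wang, \emph{Finite volume quotients of bounded domains with piecewise smooth boundary}, arXiv:2610.19807.
\bibitem{Roy} H. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Studies 66 (1971), 369--383.
\bibitem{Siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. 38 (1976), 89--100.
\bibitem{Sul} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, Ann. of Math. Studies 97 (1981), 465--496.
\bibitem{SZ} D. Sykes and I. Zelenko, \emph{On geometry of $2$-nondegenerate CR structures of hypersurface type and flag structures on leaf spaces of Levi foliations}, Adv. Math. 413 (2023).
\bibitem{Wol} S. Wolpert, \emph{The hyperbolic metric and the geometry of the universal curve}, J. Differential Geom. 31 (1990), 417--472.
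\bibitem{Yeu} S.-K. Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. 221 (2009), 547--569.
\bibitem{Zim} A. Zimmer, \emph{Smoothly bounded domains covering finite volume manifolds}, arXiv:1802.01178.
\end{thebibliography}
\end{document}
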